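\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,microtype,parskip,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{ques}{Question}
\newtheorem{defn}{Definition}
\newtheorem{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ig}{i_{\gcd}}

\begin{document}
\title[The torsion index is not a splitting degree]{The torsion index is not a splitting degree, with an application to Brauer classes}
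\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split semisimple group. By a theorem of Grothendieck, the g.c.d.\ of the degrees of the splitting fields of any $G$-torsor divides the torsion index $t(G)$. Whether a single splitting field of degree dividing $t(G)$ always exists was known for all simply connected simple groups except $\Spin_n$ with $n\geq 19$. We show that it need not exist. The groups $\Spin_{23}$ and $\Spin_{24}$ have torsion index $32$, and we write down torsors under them which no extension of degree less than $64$ splits. For powers of $\Spin_{24}$ the least splitting degree reaches $t(G)^{6/5}$. The proof uses a Borsuk--Ulam obstruction on the fan of a toric variety, together with the Golay code. As an application of the method, we show for every prime $\ell$ that the least degree of a common splitting field of a finite subgroup of ${}_{\ell}\br(F)$ can be nearly the square of the g.c.d.\ of such degrees.
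\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a field of characteristic different from two. A finite extension $L/F$ splits a regular quadratic form $q$ of dimension $n$ if $q\otimes L$ has Witt index $\lfloor n/2\rfloor$. It splits a torsor under a linear algebraic group if the torsor has an $L$-point. There are two natural ways to measure how large $L$ has to be.

\begin{defn}
Let $\xi$ be a quadratic form or a torsor over $F$. The \textbf{splitting index} $i(\xi)$ is the least degree of a field extension of $F$ which splits $\xi$. We write $\ig(\xi)$ for the g.c.d.\ of the degrees of all such extensions.
\end{defn}

For quadratic forms, $i(q)$ is the invariant studied by Gosavi \cite{Go}. Tits \cite{Ti} bounded the degrees needed to split torsors under a split simple group in terms of the type of the group. The problem of finding the best bounds was taken up by Totaro \cite{To04,To05a,To05b}.

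For the g.c.d.\ the answer is known. Let $G$ be a split semisimple group with Borel subgroup $B$. Its \textbf{torsion index} $t(G)$ is the index in $\mathrm{CH}_0(G/B)=\Z$ of the subgroup generated by products of first Chern classes of characters of $B$. Grothendieck \cite{Gr58} proved that $\ig(\xi)$ divides $t(G)$ for every $G$-torsor $\xi$, and equality holds for a versal torsor (see \cite[Section 1]{To05b}). This leaves the question of whether the g.c.d.\ is attained.

\begin{ques}
\label{ques1}
Let $G$ be a split semisimple group. Is every $G$-torsor split by a field extension of degree dividing $t(G)$?
\end{ques}

The simply connected groups of types $A_n$ and $C_n$ have no nontrivial torsors. The bounds of Tits give a positive answer for the simply connected groups $G_2$, $F_4$, $E_6$, $E_7$, and for $\Spin_n$ with $n\leq 18$. Totaro gave a positive answer for $E_8$ \cite{To04,To05a}. Among simply connected simple groups only $\Spin_n$ with $n\geq 19$ remains. There the bound of Tits is larger than the torsion index, whose value is as follows.

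\begin{thm}[Totaro {\cite[Theorem 0.1]{To05b}}]
\label{TOTARO}
The groups $\Spin_{2l+1}$ and $\Spin_{2l+2}$ have the same torsion index $2^{u(l)}$. One has
\[u(l)=l-\Big\lfloor \log_2\Big(\tbinom{l+1}{2}+1\Big)\Big\rfloor,\]
except for an explicit set of values $l=8,16,32,33,\dots$ at which $u(l)$ is larger by one. In particular $t(\Spin_{23})=t(\Spin_{24})=32$.
\end{thm}

Totaro also asked whether a homogeneous variety with a zero-cycle of degree $d$ has a closed point of degree dividing $d$ \cite[Question 0.2]{To04}. Question \ref{ques1} is the case of versal torsors under split groups. Gordon-Sarney and Suresh \cite{GSS} answered the general question negatively, using torsors under certain non-split tori and semisimple groups. On the other hand, Ofek, Reichstein and Scavia \cite{ORS} have recently obtained positive answers over iterated Laurent series fields. A torsor with $i(\xi)\neq \ig(\xi)$ does not by itself bear on Question \ref{ques1}. One needs a torsor whose splitting degrees avoid all divisors of $t(G)$, the largest g.c.d.\ that can occur.

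We give such a torsor explicitly.

\begin{notation}
\label{notn1}
Throughout, $k$ is an algebraically closed field of characteristic zero and $K$ is a field containing $k$. Let $E=K(x_j: j\in\F_{23})$, and let $F$ be the subfield fixed by the automorphism $x_j\mapsto x_{j+1}$. Let $Q\subset\F_{23}$ be the set of the eleven nonzero squares. Put
\[ a_\infty=\prod_{j\in \F_{23}}x_j,\qquad a_i=\prod_{j\in Q}x_{i-j}\quad(i\in \F_{23}),\qquad q=\langle a_\infty\rangle\perp \Tr_{E/F}\langle a_0\rangle .\]
Here $\Tr_{E/F}\langle a_0\rangle$ is the form $y\mapsto \Tr_{E/F}(a_0y^2)$ on $E$.
\end{notation}

Diagonalizing the cyclic shift shows that $F$ is purely transcendental over $K$. For $K=\mathbb{C}$, then, $q$ is a form over $\mathbb{C}(t_1,\dots,t_{23})$.

\begin{thm}[\emph{= Theorem \ref{MAIN}}]
\label{Mainprime}
The form $q$ of Notation \ref{notn1} has dimension $24$, trivial discriminant and trivial Clifford invariant. It satisfies
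\[\ig(q)=32\qquad\text{and}\qquad i(q)\geq 64.\]
More precisely, every finite extension $L/F$ which splits $q$ has a valuation, trivial on $K$, whose residue field has degree at most $[L:F]/64$ over $K$.
\end{thm}

\begin{cor}
\label{SPIN}
Question \ref{ques1} has a negative answer for $\Spin_{23}$ and $\Spin_{24}$. Each of these groups has a torsor $\xi$ over a purely transcendental extension of $k$ with $i(\xi)\geq 64$.
\end{cor}
\begin{proof}
Take $K=k$. As its discriminant and Clifford invariant are trivial, $q$ comes from a $\Spin_{24}$-torsor, and every field splitting this torsor splits $q$. Next write $a_\infty q\cong\langle 1\rangle\perp q'$. Since $-1$ is a square, $q'$ comes from a $\Spin_{23}$-torsor. Over a field splitting this torsor, $q'$ is the sum of $\langle 1\rangle$ and a hyperbolic form, so $q$ is split there too. Now apply Theorem \ref{Mainprime}.
\end{proof}

Splitting fields specialize, so the same lower bound holds for the versal torsors under these two groups. The last assertion of Theorem \ref{Mainprime} allows the loss to be accumulated. It follows that no constant multiple of $t(G)$ bounds the splitting index, even for simply connected $G$.

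\begin{cor}
\label{POWERS}
Let $s\geq 1$ and $G=(\Spin_{24})^s$. There is a $G$-torsor $\xi$ over a purely transcendental extension of $k$ with $i(\xi)\geq 64^s=t(G)^{6/5}$.
\end{cor}
\begin{proof}
The torsion index of a product is the product of the torsion indices, so $t(G)=32^s$. Put $F_0=k$. For $j\geq1$ let $F_j$ and $q_j$ be the field and the form of Notation \ref{notn1} for $K=F_{j-1}$. The forms $q_1,\dots,q_s$ come from a $G$-torsor over $F_s$.

Suppose that $L/F_s$ splits all of them. By Theorem \ref{Mainprime}, $L$ has a valuation trivial on $F_{s-1}$ whose residue field $L'$ satisfies $[L':F_{s-1}]\leq [L:F_s]/64$. The variety of maximal totally isotropic subspaces of a form is projective, so $L'$ splits $q_1,\dots,q_{s-1}$. By induction $[L:F_s]\geq 64^s$.
\end{proof}

Let us describe the proof. The fields we use have the shape $F=K(M)^\Gamma$, where $M$ is a lattice with dual $N$ and $\Gamma$ is a cyclic group. At each torus-fixed point of a suitable toric variety, the branches of an extension $L/F$ determine sublattices of $N$. If $L$ splits $q$, these sublattices map to subcodes of the Golay code whose coordinates are equal in pairs. At a single fixed point this shows that $32$ divides $[L:F]$.

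This step is not new. It is the valuation method of Tignol and Amitsur \cite{TA}, or equivalently the bound by nontoral abelian subgroups of Reichstein and Youssin \cite{RY}. The dictionary between binary codes and abelian subgroups of spin groups is due to Wood \cite{W}. Such arguments give only divisibility statements, so they cannot separate $i$ from $\ig$.

We go further by comparing all the fixed points. Adjacent fixed points give sublattices which agree on a hyperplane (Proposition \ref{BRANCH}). If $[L:F]$ is small, this produces an equivariant chain map from a skeleton of a polytope to a poset of subcodes. A theorem of Borsuk--Ulam type, in the form due to Dold \cite{D}, forbids such a map when the top homology of the poset vanishes (Proposition \ref{BU}). For the Golay code it does vanish (Lemma \ref{HOMOLOGY}). The use of the topology of a dual complex as an obstruction has a precedent in the reduction graphs of field patching \cite{HHK15}.

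\subsection{Application to splitting Brauer classes}
Let $B$ be a finite subgroup of $\br(F)$. Gosavi \cite{Go} defines $\ind(B)$ to be the least degree of an extension splitting every element of $B$. He asks whether it agrees with the g.c.d.\ of these degrees, which we denote by $\ind_{\gcd}(B)$. The same obstruction shows that the two are far apart in general, at every prime.

\begin{thm}[\emph{= Theorem \ref{BRAUER}}]
\label{Brauerprime}
Let $\lambda$ be a power of a prime $\ell$, and let $m>1$ be an odd divisor of $\lambda+1$. There are a purely transcendental extension $F/k$ of finite transcendence degree and a subgroup $B\subset{}_\ell\br(F)$ of order $\lambda$ such that
\[\ind_{\gcd}(B)=\lambda\qquad\text{and}\qquad \min\{m\lambda,\ \lambda^2/\ell\}\leq \ind(B)\leq m\lambda .\]
\end{thm}

For example, $\lambda=8$ and $m=3$ give a group of $2$-torsion classes with $\ind(B)=24$. If $\lambda$ is any even power of $\ell$, we may take for $m$ the odd part of $\lambda+1$, which is at least $\lambda/2$. Then $\ind(B)\geq \ind_{\gcd}(B)^2/\ell$.

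\begin{remark}
We do not determine $i(q)$ exactly; the bound of Tits gives $i(q)\leq 128$. We do not decide Question \ref{ques1} for $\Spin_n$ with $19\leq n\leq 22$ or $n\geq 25$. The fields in Theorem \ref{Brauerprime} have transcendence degree growing with $\lambda$. Hence we also leave open \cite[Question 1]{Go}, which asks whether $\ind(B)$ is bounded over a fixed function field.
\end{remark}

\section{Toric Preliminaries}
\label{TORIC}
In this section and the next we work in the following generality.

\begin{notation}
\label{notn2}
Let $M$ be a lattice of rank $n$ with dual lattice $N$, and let $\Gamma$ be a finite subgroup of $\mathrm{GL}(M)$. We write $x^u$ for the monomial in $K[M]$ attached to $u\in M$. Let $E=K(M)$ be the fraction field of $K[M]$, and let $F=E^\Gamma$. For a rational cone $\tau\subset N_\R$ we put $N_\tau=N\cap\R\tau$. We fix an algebraic closure $\Kb$ of $K$ and an injective homomorphism $\zeta:\Q/\Z\to k^*$.
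\end{notation}

Let $N'\subset N$ be a sublattice of finite index. Its dual $M'\subset M_\Q$ contains $M$, and $K(M')/E$ has degree $[N:N']$. Choose a basis of $N$, and order $M'$ lexicographically by the pairings with the basis vectors. Let $\Kb((M'))$ be the field of series $\sum c_ux^u$ with $c_u\in\Kb$ and well-ordered support in $M'$. This is an iterated Laurent series field in $n$ variables over $\Kb$, and it contains $K(M')$.

Let $\ell$ be a prime. We identify $\bigwedge^2(M/\ell M)$ with the group of alternating bilinear forms on $N/\ell N$. For $\omega=\sum u_i\wedge u_i'$ we put
\[\alpha_\omega=\sum (x^{u_i},x^{u_i'})_\ell\in{}_\ell\br(E).\]
Since $-1$ is an $\ell$-th power, $\omega\mapsto\alpha_\omega$ is a well-defined $\Gamma$-equivariant homomorphism.

\begin{lemma}
\label{LAURENT}
Let $N'$ and $M'$ be as above.
\begin{enumerate}[label=(\alph*)]
\item Let $u_1,\dots,u_{2t}\in M$. If $\langle x^{u_1},\dots,x^{u_{2t}}\rangle$ is hyperbolic over $\Kb((M'))$, then the indices can be matched in pairs $\{i,j\}$ so that $\langle u_i-u_j,N'\rangle\subset 2\Z$ for each pair.
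\item If $\alpha_\omega$ is split by $\Kb((M'))$, then $\omega$ vanishes on the image of $N'$. If $\omega$ vanishes on the image of $N'$, then $\alpha_\omega$ is split by $K(M')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By repeated use of Springer's theorem \cite[Chapter VI]{Lm}, the Witt ring of $\Kb((M'))$ is the group ring $\F_2[M'/2M']$. So each class of $M'/2M'$ occurs an even number of times among the $u_i$. This is (a).

By repeated use of the split residue sequence for Laurent series fields \cite[Chapter 6]{GS}, the symbol map $\bigwedge^2(M'/\ell M')\to\br(\Kb((M')))$ is injective. The map $\bigwedge^2(M/\ell M)\to\bigwedge^2(M'/\ell M')$ is restriction of forms to $N'$. Both assertions of (b) follow.
\end{proof}

We will use Abhyankar's lemma \cite[Expos\'e XIII, 5.3]{Gr71} in the following form. Let $\Omega$ be an algebraically closed field of characteristic zero, and let $g$ be a monic polynomial of degree $d$ over $\Omega[[y_1,\dots,y_t]][1/y_1\cdots y_t]$ whose discriminant is a unit. Then $g$ has $d$ distinct roots in the domain
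\[\Omega\{y_1,\dots,y_t\}:=\bigcup_{c\geq1}\Omega[[y_1^{1/c},\dots,y_t^{1/c}]][1/y_1\cdots y_t].\]

\begin{prop}
\label{BRANCH}
Let $L/F$ be a field extension of degree $d$. There is a smooth projective $\Gamma$-invariant fan $\Delta$ in $N_\R$, and for each maximal cone $\sigma\in\Delta$ a set $S_\sigma$ of $d$ elements with commuting actions of $N$ and $\Gal(\Kb/K)$, such that the following hold. Write $N(s)\subset N$ for the stabilizer of $s\in S_\sigma$, and $M(s)$ for its dual lattice.
\begin{enumerate}[label=(\alph*)]
\item For $\gamma\in\Gamma$ there is a bijection $S_\sigma\to S_{\gamma\sigma}$, $s\mapsto\gamma s$, with $N(\gamma s)=\gamma N(s)$.
\item If two maximal cones $\sigma,\sigma'$ share a facet $\tau$, then $S_\sigma$ and $S_{\sigma'}$ are isomorphic as $N_\tau$-sets.
\item For $s\in S_\sigma$ there is an $F$-embedding $L\subset\Kb((M(s)))$, for a suitable lexicographic order.
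\item Let $f(s)$ be the number of Galois conjugates of the orbit $Ns$. Then $L$ has a valuation, trivial on $K$, whose residue field has degree at most $f(s)$ over $K$.
\end{enumerate}
\end{prop}
\begin{proof}
The field $F$ is the fraction field of $K[M]^\Gamma$. So we may write $L=F[X]/(g)$, where $g$ is monic with coefficients in $K[M]^\Gamma$. Let $\delta\in K[M]^\Gamma$ be a nonzero multiple of the discriminant of $g$ whose Newton polytope has dimension $n$. The inner normal fan of this polytope is complete and $\Gamma$-invariant. By \cite[Th\'eor\`eme 1]{CTHS} it has a smooth projective $\Gamma$-invariant subdivision $\Delta$.

Let $\sigma$ be a maximal cone of $\Delta$. It is generated by a basis $\nu_1,\dots,\nu_n$ of $N$. Let $y_1,\dots,y_n$ be the monomials given by the dual basis. Since $\sigma$ lies in the normal cone of a vertex $u_0$ of the Newton polytope, we have
\begin{equation}
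\label{UNIT}
\delta=x^{u_0}\,\delta_\sigma(y_1,\dots,y_n),\qquad \delta_\sigma\in K[y_1,\dots,y_n],\quad \delta_\sigma(0)\neq0 .
\end{equation}
Hence $g$ has $d$ distinct roots in $R_\sigma:=\Kb\{y_1,\dots,y_n\}$. We let $S_\sigma$ be the set of these roots.

The elements of $R_\sigma$ are series $\sum c_ux^u$ with $u\in M_\Q$. We let $\nu\in N$ act by $x^u\mapsto\zeta(\langle u,\nu\rangle)x^u$, and we let $\Gal(\Kb/K)$ act on the coefficients. These actions commute, because $K$ contains the roots of unity. Both fix $K[M]$, so both preserve $S_\sigma$.

(a) The substitution $x^u\mapsto x^{\gamma u}$ is an isomorphism $R_\sigma\to R_{\gamma\sigma}$. It fixes the coefficients of $g$ and carries the action of $\nu$ to that of $\gamma\nu$.

(b) Number the generators of $\sigma$ so that $\nu_1,\dots,\nu_{n-1}$ generate $\tau$, and put $z=y_n$. The last generator of $\sigma'$ has the form $-\nu_n+\sum_{i<n}b_i\nu_i$ with $b_i\in\Z$. So the monomials attached to $\sigma'$ are $y_1z^{b_1},\dots,y_{n-1}z^{b_{n-1}}$ and $z^{-1}$.

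Let $\Omega$ be any algebraically closed field containing $K(z)$. Then $K[M]$ is a subring of $R_\Omega:=\Omega\{y_1,\dots,y_{n-1}\}$. The group $N_\tau$ acts $\Omega$-linearly on $R_\Omega$, by the same formula as above on the $y_i^{1/c}$. By \eqref{UNIT} we have $\delta_\sigma(0,\dots,0,z)\neq0$. Hence $g$ has $d$ distinct roots in $R_\Omega$, and they form an $N_\tau$-set $S_\Omega$. An algebraic closure of $K(z)$ embeds in every $\Omega$, so up to isomorphism $S_\Omega$ is independent of $\Omega$.

Take for $\Omega$ the field of Puiseux series in $z$ over $\Kb$. Collecting terms gives an $N_\tau$-equivariant inclusion $R_\sigma\subset R_\Omega$ over $K[M]$. Thus $S_\sigma\cong S_\Omega$. Take for $\Omega'$ the field of Puiseux series in $z^{-1}$. The substitution $(y_iz^{b_i})^{1/c}=z^{b_i/c}y_i^{1/c}$ gives an inclusion $R_{\sigma'}\subset R_{\Omega'}$ over $K[M]$. It is $N_\tau$-equivariant, since $N_\tau$ fixes all roots of $z$. Therefore $S_{\sigma'}\cong S_{\Omega'}\cong S_\Omega\cong S_\sigma$.

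(c) The series $s$ is fixed by $N(s)$, so its support lies in $M(s)$. This support is well ordered for the lexicographic order defined by $\nu_1,\dots,\nu_n$. The embedding is $X\mapsto s$.

(d) Restrict the natural valuation of $\Kb((M(s)))$ to $L=F(s)$. The residue of an integral element is its constant coefficient. Let $H\subset\Gal(\Kb/K)$ be the stabilizer of the orbit $Ns$, a closed subgroup of index $f(s)$. For $\phi\in H$ choose $\nu\in N$ with $\phi s=\nu s$. Then $\phi y=\nu y$ for all $y\in L$. As $\nu$ does not change constant coefficients, the residue field of $L$ is fixed by $H$.
\end{proof}

\section{A Borsuk--Ulam Obstruction}
We now keep only the combinatorial content of Proposition \ref{BRANCH}. If $\NN$ is a multiset of sublattices of $N$, we write $\NN\cap N_\tau$ for the multiset of their intersections with $N_\tau$.

\begin{defn}
Let $\Delta$ be a smooth projective $\Gamma$-invariant fan in $N_\R$. A \textbf{system of sublattices of weight $w$} on $\Delta$ assigns to each maximal cone $\sigma$ a multiset $\NN_\sigma$ of $w$ sublattices of finite index in $N$, such that
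\begin{enumerate}[label=(\roman*)]
\item $\NN_{\gamma\sigma}=\gamma\NN_\sigma$ for all $\gamma\in\Gamma$;
\item $\NN_\sigma\cap N_\tau=\NN_{\sigma'}\cap N_\tau$ whenever $\sigma$ and $\sigma'$ share a facet $\tau$.
\end{enumerate}
\end{defn}

By Proposition \ref{BRANCH}(a) and (b), the multisets $\{N(s):s\in S_\sigma\}$ form a system of weight $[L:F]$.

The next lemma is a chain-level version of Dold's theorem \cite{D}. We include the proof because we need it for chain maps of arbitrary degree.

\begin{lemma}
\label{DOLD}
Let $\Gamma$ be cyclic of order $m>1$, let $\Lambda=(\Z/m)[\Gamma]$, and let $h\geq1$. Let $A_\bullet$ and $B_\bullet$ be complexes of $\Lambda$-modules in nonnegative degrees, with surjective augmentations $\varepsilon$ to $\Z/m$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item the reduced homology of $A_\bullet$ vanishes in degrees less than $h$;
\item $B_\bullet$ is a bounded complex of finitely generated free modules, and $H_i(B_\bullet)=0$ for $i\geq h$.
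\end{enumerate}
If $\varphi:A_\bullet\to B_\bullet$ is a $\Lambda$-linear chain map with $\varepsilon\varphi=w\varepsilon$, then $m$ divides $w$.
\end{lemma}
\begin{proof}
The ring $\Lambda$ is self-injective, so an injection from a finitely generated projective module splits. Descending from the top degree, we find that $\partial B_h$ is a direct summand of $B_{h-1}$. Replace $B_{h-1}$ by $B_{h-1}/\partial B_h$ and all higher terms by zero. This gives an augmented quotient complex $B'_\bullet$ of projective modules, which vanishes in degrees at least $h$.

Let $R_\bullet$ be the periodic free resolution of $\Z/m$. Each $R_i$ equals $\Lambda$, and the differentials are alternately $\gamma-1$ and $\sum_j\gamma^j$, where $\gamma$ generates $\Gamma$. Let $R_{\leq h}$ be its subcomplex of terms of degree at most $h$. By (a) there is a chain map $R_{\leq h}\to A_\bullet$ preserving augmentations. By projectivity there is also one $B'_\bullet\to R_\bullet$. The composite
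\[R_{\leq h}\longrightarrow A_\bullet\xrightarrow{\ \varphi\ } B_\bullet\longrightarrow B'_\bullet\longrightarrow R_\bullet\]
lifts multiplication by $w$. It is therefore homotopic to $w$ times the inclusion.

After applying $-\otimes_\Lambda\Z/m$ all differentials of $R_\bullet$ vanish, so the two maps become equal. In degree $h$ the first is zero and the second is multiplication by $w$ on $\Z/m$.
\end{proof}

By the homology of a poset we mean that of its order complex, whose simplices are the chains in the poset.

\begin{prop}
\label{BU}
In Notation \ref{notn2}, let $\Gamma$ be cyclic of order $m>1$. Let $\rho:N\to V$ be a $\Gamma$-equivariant surjection onto an $\F_\ell$-vector space of dimension $r$. Let $\PP$ be a $\Gamma$-stable set of nonzero subspaces of $V$ which contains all nonzero subspaces of its members, ordered by inclusion. Suppose that $\Gamma$ acts freely on $\PP$, and that for some $h\geq1$
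\[H_i(\PP,\Z/m)=0\quad\text{for all } i\geq h.\]
Let $(\NN_\sigma)$ be a system of sublattices of weight $w$, each of whose members $N'$ satisfies
\[\rho(N')\in\PP\qquad\text{and}\qquad [N:N']<\ell^{\,r-h}.\]
Then $m$ divides $w$.
\end{prop}
\begin{proof}
We may assume $w>0$, so that $h<r\leq n$. The underlying fan $\Delta$ is the normal fan of a polytope, and its cones of codimension $j$ correspond to the faces of dimension $j$. Let $X$ be the poset of cones of codimension at most $h$. Its order complex is the barycentric subdivision of the $h$-skeleton of the polytope. Hence the reduced homology of $X$ vanishes in degrees less than $h$.

Let $\tau\in X$. The maximal cones containing $\tau$ correspond to the vertices of a face, and the graph of vertices and edges of this face is connected. An edge of it corresponds to a common facet of two maximal cones, and this facet contains $\tau$. By condition (ii), the multiset $\NN_\sigma\cap N_\tau$ is therefore the same for all maximal cones $\sigma\supset\tau$.

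For $N'\in\NN_\sigma$, the group $N/N_\tau$ is free of rank at most $h$, so
\[ [V:\rho(N'\cap N_\tau)]\ \leq\ [V:\rho(N_\tau)]\cdot[N_\tau:N'\cap N_\tau]\ \leq\ \ell^h\,[N:N']\ <\ \ell^r.\]
Thus $\rho(N'\cap N_\tau)$ is a nonzero subspace of $\rho(N')$, and it belongs to $\PP$.

Let $A_\bullet$ and $B_\bullet$ be the simplicial chain complexes of $X$ and $\PP$ with coefficients in $\Z/m$. Given a simplex $\tau_0\subsetneq\dots\subsetneq\tau_j$ of $X$, choose a maximal cone $\sigma\supset\tau_j$ and put
\[\varphi[\tau_0,\dots,\tau_j]=\sum_{N'\in\NN_\sigma}\big[\rho(N'\cap N_{\tau_0}),\dots,\rho(N'\cap N_{\tau_j})\big].\]
A term with a repeated entry is read as zero. The sum depends only on the multiset $\NN_\sigma\cap N_{\tau_j}$, so it is independent of $\sigma$. In particular one cone $\sigma$ serves for a simplex and for all its faces, and $\varphi$ is a chain map. It is equivariant by condition (i), and $\varepsilon\varphi=w\varepsilon$.

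An element of $\Gamma$ which preserves a chain in $\PP$ fixes each of its members. So $B_\bullet$ is a complex of free $\Lambda$-modules, and Lemma \ref{DOLD} applies.
\end{proof}

\section{Main Result}
We return to Notation \ref{notn1}. Let $I=\F_{23}\cup\{\infty\}$, and identify vectors in $\F_2^I$ with subsets of $I$. Let $C\subset\F_2^I$ be the span of the words
\[c_j=(Q+j)\cup\{\infty\},\qquad j\in\F_{23}.\]
This is the extended binary Golay code \cite[Chapters 16 and 20]{MS}. It is self-dual of dimension $12$, it contains the all-one word $\one$, and its nonzero words have weight $8$, $12$, $16$ or $24$. The group $\Gamma=\Z/23$ acts on $I$ by translation, fixing $\infty$, and preserves $C$.

A \textbf{pairing} $\pi$ is a partition of $I$ into twelve pairs. We write $C_\pi$ for the subspace of words of $C$ which are unions of pairs of $\pi$. It always contains $\one$.

\begin{lemma}
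\label{GOLAY}
Let $\pi$ be a pairing.
\begin{enumerate}[label=(\alph*)]
\item $\dim C_\pi\leq7$.
\item If $\dim C_\pi=7$, there is a word $O\in C_\pi$ of weight $8$ which lies in $C_{\pi'}$ for every pairing $\pi'$ with $\dim C_{\pi'}=7$ and $\dim(C_\pi\cap C_{\pi'})=6$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_{12}$ be the classes of the pairs of $\pi$ in $\F_2^I/C$, and let $W_\pi$ be their span. We identify $C_\pi$ with the space $D\subset\F_2^{12}$ of linear relations among the $p_i$. Thus $\dim C_\pi=12-\dim W_\pi$. Since $C$ is self-dual, $C_\pi$ is the annihilator of $W_\pi$ in $C$, so $W_\pi$ determines $C_\pi$.

A relation with $t$ terms gives a word of $C$ of weight $2t$. Hence $t$ is even and $t\neq2$. It follows that the $p_i$ are distinct, and that they lie in an affine hyperplane $\mathbb{A}\subset W_\pi$ not containing $0$. So $2^{\dim W_\pi-1}\geq12$, which gives (a).

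Suppose now that $\dim C_\pi=7$, so that $\mathbb{A}$ has $16$ points. These points add up to zero. So do the twelve points $p_i$, because $\one\in C$. The four remaining points therefore add up to zero, and form an affine plane $\Pi$. The $p_i$ fill the three other planes of $\mathbb{A}$ parallel to $\Pi$. Call the corresponding three subsets of $\{1,\dots,12\}$ the \emph{rows}. Each row is a relation, hence gives a word of weight $8$ in $C_\pi$. We let $O$ be one of these three words.

The orthogonal $D^\perp\subset\F_2^{12}$ consists of the restrictions to the $p_i$ of linear functionals on $W_\pi$. A nonzero functional is either constantly $1$ on $\mathbb{A}$, or takes the value $1$ exactly on an affine hyperplane of $\mathbb{A}$. Such a hyperplane has eight points, of which at most four lie in $\Pi$. If it contains $\Pi$, it is the union of $\Pi$ and a parallel plane. We conclude:
\begin{equation}
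\label{DUAL}
\text{a nonzero word of $D^\perp$ of weight at most $4$ is a row.}
\end{equation}
In particular the coordinate functionals $\epsilon_1,\dots,\epsilon_{12}$ on $D$ are distinct.

Let $\pi'$ be as in (b). Then $H=C_\pi\cap C_{\pi'}$ is the kernel of a nonzero functional $\phi$ on $D$. Call two points of $I$ equivalent if every word of $H$ has the same coordinate at both. Each equivalence class is a union of pairs of $\pi$, and also a union of pairs of $\pi'$. For $i\neq j$, the $i$-th and $j$-th pairs of $\pi$ lie in one class if and only if $\epsilon_i+\epsilon_j=\phi$.

Suppose that this equation holds for at most one set $\{i,j\}$. Then at least ten classes have two elements, and these are pairs common to $\pi$ and $\pi'$. A proper subspace of $W_\pi$ contains at most eight points of $\mathbb{A}$, so these ten pairs span $W_\pi$. Thus $W_\pi\subset W_{\pi'}$. Both spaces have dimension $5$, so $C_\pi=C_{\pi'}$, a contradiction.

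Hence the equation holds for two different sets $\{i,j\}$ and $\{i',j'\}$. Their symmetric difference is a nonzero word of $D^\perp$, so by \eqref{DUAL} it is a row. In particular $i$ and $j$ lie in the same row. Then $\phi=\epsilon_i+\epsilon_j$ vanishes on each of the three rows, and $O\in H$.
\end{proof}

Put $V=C/\langle\one\rangle$, a space of dimension $11$. Let $\PP$ be the poset of nonzero subspaces of $V$ which are contained in $C_\pi/\langle\one\rangle$ for some pairing $\pi$. By Lemma \ref{GOLAY}(a), its members have dimension at most $6$.

\begin{lemma}
\label{HOMOLOGY}
The group $\Gamma$ acts freely on $\PP$, and $H_i(\PP,\Z/23)=0$ for $i\geq5$.
\end{lemma}
\begin{proof}
The order of $2$ modulo $23$ is $11$, and $\Gamma$ acts nontrivially on $V$. Hence $V$ is irreducible, and no member of $\PP$ is invariant. Since $\Gamma$ has prime order, the action is free.

The order complex of $\PP$ has dimension at most $5$. So it suffices to show that every $5$-cycle $z$ is zero. A $5$-simplex is a chain $U_1\subset\dots\subset U_6$ with $\dim U_j=j$. Grouping the simplices by their largest member, write
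\[z=\sum_{U}z_U*U .\]
Here $U$ runs over the members of dimension $6$, each $z_U$ is a $4$-chain made of proper subspaces of $U$, and $*\,U$ means appending $U$. The equation $\partial z=0$ says that $\partial z_U=0$ for each $U$ and that $\sum_Uz_U=0$.

Fix $U=C_\pi/\langle\one\rangle$. Let $v\in U$ be the class of the word $O$ of Lemma \ref{GOLAY}(b). It is nonzero, as $O$ has weight $8$. Since $\sum z_U=0$, each simplex occurring in $z_U$ also occurs in $z_{U'}$ for some $U'\neq U$. Its member of dimension $5$ is then $U\cap U'$, which contains $v$. So $z_U$ is a cycle on the poset
\[\PP_v=\{W\subset U: W\neq0,\ W+\langle v\rangle\neq U\}.\]
The inclusions $W\subset W+\langle v\rangle\supset\langle v\rangle$ show that $\PP_v$ is contractible \cite[1.5]{Qu}. Its order complex has dimension $4$, so it carries no nonzero $4$-cycle. Thus $z_U=0$ for all $U$.
\end{proof}

We can now prove the main theorem.

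\begin{thm}
\label{MAIN}
The form $q$ of Notation \ref{notn1} has dimension $24$, trivial discriminant and trivial Clifford invariant. It satisfies $\ig(q)=32$ and $i(q)\geq64$. More precisely, every finite extension $L/F$ which splits $q$ has a valuation, trivial on $K$, whose residue field has degree at most $[L:F]/64$ over $K$.
\end{thm}
\begin{proof}
Let $M$ be the lattice of monomials in the $x_j$, and let $(\nu_j)$ be the basis of $N$ dual to the $x_j$. We are then in the situation of Notation \ref{notn2}. Define an equivariant surjection $\tilde\rho:N\to C$ by $\nu_j\mapsto c_j$, and let $\rho:N\to V$ be its composite with the projection.

For $i\in I$, the monomial $a_i$ is the product of those $x_j$ for which $i\in c_j$. Writing $a_i=x^{u_i}$, we therefore have
\begin{equation}
\label{COORD}
\langle u_i,\nu\rangle\equiv\tilde\rho(\nu)_i\pmod 2\qquad(\nu\in N).
\end{equation}
The conjugates of $a_0$ over $F$ are the $a_i$ with $i\in\F_{23}$. Hence $q\otimes E$ is the diagonal form $\langle a_i: i\in I\rangle$.

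\textbf{Step 1: the invariants of $q$.} Since $-1$ is a square, the discriminant of $q\otimes E$ is $\prod_ia_i=\prod_jx_j^{12}$, which is a square. Its Clifford invariant is $\sum(a_i,a_{i'})$, summed over the two-element subsets $\{i,i'\}$ of $I$. Expand this bilinearly. We have $(x_j,x_j)=0$. For $j\neq j'$, the symbol $(x_j,x_{j'})$ occurs $12^2-|c_j\cap c_{j'}|$ times, an even number because $C$ is self-dual. So both invariants vanish over $E$. As $[E:F]$ is odd, they vanish over $F$. Hence $q$ comes from a $\Spin_{24}$-torsor, and $\ig(q)$ divides $32$ by Theorem \ref{TOTARO}.

\textbf{Step 2: one cone at a time.} Let $L/F$ be an extension of degree $d$ which splits $q$, and take $\Delta$ and the sets $S_\sigma$ from Proposition \ref{BRANCH}. Let $s\in S_\sigma$. By part (c) of that proposition, $q$ is hyperbolic over $\Kb((M(s)))$. By Lemma \ref{LAURENT}(a) and \eqref{COORD}, there is a pairing $\pi$ with $\tilde\rho(N(s))\subset C_\pi$. Thus $\rho(N(s))$ is zero or a member of $\PP$, and it has dimension at most $6$.

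The size $e(s)=[N:N(s)]$ of the orbit $Ns$ is a multiple of $[V:\rho(N(s))]$, hence of $32$. Summing over the orbits in $S_\sigma$, we see that $32$ divides $d$. Together with Step 1 this gives $\ig(q)=32$.

\textbf{Step 3: all cones together.} By Proposition \ref{BRANCH}(d), the last assertion of the theorem follows if $f(s)\leq d/64$ for some $\sigma$ and some $s\in S_\sigma$. That assertion implies $d\geq64$. Suppose on the contrary that $f(s)>d/64$ for all $\sigma$ and all $s$.

The orbit of $s$ under $N\times\Gal(\Kb/K)$ has $e(s)f(s)$ elements, and
\[e(s)f(s)>32\cdot\frac{d}{64}=\frac d2.\]
So each $S_\sigma$ is a single orbit, and $e(s)=d/f(s)<64$. The two actions commute and $N$ is abelian. Hence all elements of $S_\sigma$ have the same stabilizer in $N$, which we call $N^\sigma$.

By Proposition \ref{BRANCH}(a) and (b), the one-element multisets $\{N^\sigma\}$ form a system of sublattices of weight $1$. Each $N^\sigma$ has index less than $64=2^{11-5}$. In particular $\rho(N^\sigma)\neq0$, so $\rho(N^\sigma)\in\PP$ by Step 2. By Lemma \ref{HOMOLOGY}, Proposition \ref{BU} applies with $\ell=2$, $r=11$, $h=5$ and $m=23$. It says that $23$ divides $1$, which is absurd.
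\end{proof}

\section{Lower bounds for the index of a group of Brauer classes}
For Brauer classes we can arrange that the poset $\PP$ has contractible components, so that Proposition \ref{BU} applies with $h=1$.

\begin{thm}
\label{BRAUER}
Let $\lambda$ be a power of a prime $\ell$, and let $m>1$ be an odd divisor of $\lambda+1$. There are a purely transcendental extension $F/k$ of finite transcendence degree and a subgroup $B\subset{}_\ell\br(F)$ of order $\lambda$ such that
\[\ind_{\gcd}(B)=\lambda\qquad\text{and}\qquad \min\{m\lambda,\ \lambda^2/\ell\}\leq \ind(B)\leq m\lambda .\]
\end{thm}
\begin{proof}
Let $V=\F_{\lambda^2}$, and let $r$ be its dimension over $\F_\ell$, so that $\ell^r=\lambda^2$. Let $\Gamma$ be the subgroup of order $m$ of $\F_{\lambda^2}^*$, acting on $V$ by multiplication. View $V$ as a plane over $\F_\lambda$, and choose a nonzero alternating form $\beta:V\times V\to\F_\lambda$. The elements of $\Gamma$ have norm $1$, so they preserve $\beta$.

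Consider the $\lambda$ alternating forms $\Tr_{\F_\lambda/\F_\ell}(c\beta)$, where $c\in\F_\lambda$. They all vanish on an $\F_\ell$-subspace $U$ if and only if $\beta$ does. This happens if and only if $U$ lies in an $\F_\lambda$-line. Let $\PP$ be the poset of nonzero subspaces of this kind. It is a disjoint union of posets with a largest element, one for each line. Hence $H_i(\PP,\Z/m)=0$ for $i\geq1$. As $m$ is odd and divides $\lambda+1$, we have $\Gamma\cap\F_\lambda^*=1$. So $\Gamma$ acts freely on the lines, and therefore on $\PP$.

Choose an equivariant surjection $\rho:N=\Z[\Gamma]^r\to V$, and use Notation \ref{notn2} with $K=k$. The cyclic group $\Gamma$ permutes a basis of $M$, so $F$ is purely transcendental over $k$. Pull back our $\lambda$ forms along $\rho$. They define $\Gamma$-invariant classes $\alpha_\omega\in{}_\ell\br(E)$, which are distinct by Lemma \ref{LAURENT}(b) with $N'=N$. Since $m$ is prime to $\ell$, restriction identifies ${}_\ell\br(F)$ with the $\Gamma$-invariants of ${}_\ell\br(E)$. We obtain a subgroup $B\subset{}_\ell\br(F)$ of order $\lambda$.

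Let $N'$ be the preimage in $N$ of an $\F_\lambda$-line. By Lemma \ref{LAURENT}(b) the field $k(M')$ splits $B$, and it has degree $m\lambda$ over $F$. Splitting the elements of $B$ one after another gives also a splitting field whose degree is a power of $\ell$. Hence $\ind(B)\leq m\lambda$, and $\ind_{\gcd}(B)$ divides $\lambda$.

Now let $L/F$ be any extension of degree $d$ which splits $B$, and apply Proposition \ref{BRANCH}. By Lemma \ref{LAURENT}(b), each $\rho(N(s))$ lies in an $\F_\lambda$-line. So every $N$-orbit in $S_\sigma$ has size divisible by $\lambda$. Thus $\lambda$ divides $d$, and $\ind_{\gcd}(B)=\lambda$.

Suppose finally that $d<\lambda^2/\ell=\ell^{r-1}$. The stabilizers $N(s)$ form a system of weight $d$. They have index at most $d$, and their images in $V$ lie in $\PP$. Proposition \ref{BU} with $h=1$ shows that $m$ divides $d$. Hence $m\lambda$ divides $d$, and the lower bound follows.
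\end{proof}

\end{document}
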